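# Stability of Supersonic Conical Shocks for the Full Euler Equations at All Mach Numbers: Direct and Inverse Problems for Lipschitz Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady axisymmetric flow of a polytropic gas past an infinite Lipschitz cone, governed by the full Euler equations. We prove that every Taylor–Maccoll flow that is supersonic on the cone is stable under small BV perturbations, whether the shape of the cone or the pressure on its surface is prescribed. There is no further restriction on the incoming Mach number, the adiabatic exponent, the cone angle, or the shock strength. We first show that the linearized problem, entropy waves included, has no non-decaying mode. We then design a Glimm-type scheme in nonlocally modified unknowns, for which the total variation decays up to terms of lower order. Together, these facts yield global entropy solutions that converge to a conical flow outside a thin entropy layer.

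## 1. Introduction

A uniform supersonic stream that meets a sharp circular cone produces an attached conical shock, followed by the self-similar flow of Taylor and Maccoll [7, 17]. We ask whether this flow persists globally when the cone, or the pressure on it, is perturbed.

Let $x$ be the axial coordinate, $y>0$ the distance to the axis, and $\mathbf u=(u,v)=q(\cos\vartheta,\sin\vartheta)$ the velocity. For a uniform incoming flow with velocity $(u_\infty,0)$, the steady full Euler equations are
$$
\operatorname{div}(y\rho\mathbf u)=0,\qquad \operatorname{div}(y\rho\,\mathbf u\otimes\mathbf u)+y\nabla p=0,\qquad \frac{q^2}2+\frac{c^2}{\gamma-1}=\frac{u_\infty^2}2+\frac{c_\infty^2}{\gamma-1}. \tag{1.1}
$$
Here $\gamma>1$ and $c^2=\gamma p/\rho$. The entropy $S$ is defined by $p=(\rho e^S)^\gamma$, and $M=q/c$ is the Mach number. The unknown is $U=(p,\vartheta,S)$, and $U_\infty$ is the incoming state.

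Write $(x,y)=R(\cos\theta,\sin\theta)$. For $\arcsin M_\infty^{-1}<\sigma<\frac\pi2$, let $G(\sigma)$ be the state behind a shock of inclination $\sigma$ with upstream state $U_\infty$. The Taylor–Maccoll flow $\bar U_\sigma(\theta)$ starts from $\bar U_\sigma(\sigma)=G(\sigma)$ and has constant entropy. Its velocity $\mathbf u=w\mathbf e_R-n\mathbf e_\theta$ satisfies
$$
w'=-n,\qquad n'=w+P\kappa,\qquad\text{where }\ \kappa=w-n\cot\theta,\quad P=(1-n^2/c^2)^{-1}. \tag{1.2}
$$
The cone angle $\theta_c(\sigma)\in(0,\sigma)$ is the angle at which $n$ vanishes.

We seek a generating curve $\Gamma=\{y=b(x)\}$ with $b(0)=0$, and a flow in $\Omega=\{x>0,\ y>b(x)\}$, such that
$$
v=b'(x)u,\qquad \Pi U=g(x)\qquad\text{on }\Gamma. \tag{1.3}
$$
There are two choices of $\Pi$.

**Direct problem:** $\Pi U=\vartheta$. The cone $b(x)=\int_0^x\tan g$ is given.

**Inverse problem:** $\Pi U=p$. The surface pressure is given, and the cone is unknown.

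In both cases, put $g_\sigma=\Pi\bar U_\sigma(\theta_c(\sigma))$. We make the following assumptions.

**(A1)** $M_\infty>1$, and the reference flow $\bar U_{\sigma_0}$ satisfies $M>1$ on its cone.

**(A2)** $g\in BV(0,\infty)$ is right-continuous.

Since $M$ is smallest on the cone, (A1) says only that the reference flow is supersonic. It does not imply $u>c$, so $x$ cannot serve as a time variable. We use instead
$$
t=\log R-K(\theta),\qquad K(\theta)=\int_{\sigma_0}^\theta\frac{Pwn}{c^2}\,d\theta, \tag{1.4}
$$
where the integrand is evaluated on $\bar U_{\sigma_0}$.

**Definition 1.1** (Entropy solutions). An entropy solution consists of a Lipschitz function $b$ and a bounded function $U$, locally of bounded variation in $\overline\Omega\setminus\{0\}$, such that:

1. (1.1) and $\operatorname{div}(y\rho\mathbf uS)\ge0$ hold in the sense of distributions in $\Omega$;
2. $U=U_\infty$ on $x=0$, and the trace of $U$ satisfies (1.3) almost everywhere.

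**Main Theorem** (Existence and stability). *Let $\gamma>1$, and let (A1)–(A2) hold. There are $\varepsilon_0,\nu,C>0$, depending only on $\gamma$, $U_\infty$, and $\sigma_0$, such that, if*
$$|g(0+)-g_{\sigma_0}|+\mathrm{T.V.}\,g\le\varepsilon_0,$$
*then the following statements hold for both the direct and the inverse problem.*

(i) Global existence: *There is an entropy solution that equals $U_\infty$ above a Lipschitz leading shock $y=\chi(x)$ issuing from the vertex, and*
$$
\mathrm{T.V.}\,b'+\mathrm{T.V.}\,\chi'+\mathrm{T.V.}\,p|_\Gamma+\sup_{t\in\mathbb R}\|U-\bar U_{\sigma(t)}\|_{BV(\Sigma_t)}\le C\,\mathrm{T.V.}\,g. \tag{1.5}
$$
*Here $\Sigma_t=\{\theta_b(t)<\theta<\theta_\chi(t)\}$ is the level arc of $t$ between the cone and the shock, and $\sigma(t)$ is the unique angle near $\sigma_0$ with $g_{\sigma(t)}=g(e^t)$.*

(ii) Asymptotic behavior: *For every $t\in\mathbb R$, with $\sigma=\sigma(t)$,*
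$$
\begin{aligned}
&|\theta_b-\theta_c(\sigma)|+|\theta_\chi-\sigma|+\big\|\big(p-\bar p_\sigma,\ \vartheta-\bar\vartheta_\sigma,\ (\theta-\theta_b)(S-\bar S_\sigma)\big)\big\|_{BV(\Sigma_t)}\\
&\qquad\le C\int_0^\infty e^{-\nu|t-\log x|}\,|dg(x)|.
\end{aligned}\tag{1.6}
$$
*In this sense, the flow tends to the Taylor–Maccoll flow determined by $g(\infty)$ at infinity, and to the one determined by $g(0+)$ at the vertex. If $g$ is eventually constant, the rate at infinity is $O(R^{-\nu})$.*

The weight $\theta-\theta_b$ accounts for the entropy layer, formed by the gas that has crossed the shock near the vertex and then stays along the cone. The constants are not claimed to be uniform in the reference flow. Uniqueness and non-axisymmetric perturbations are not treated here.

Global weak solutions past a perturbed cone were first constructed by Lien–Liu [16], for a slender cone, a weak leading shock, and large $M_\infty$. They also described the thin layer along the cone. For potential flow with large $M_\infty$, Wang–Zhang [18] removed the restriction to slender cones when $1<\gamma<3$, and Chen–Kuang–Zhang [1] treated $\gamma=1$. The inverse problem was solved by Chen–Pu–Zhang [2], again for potential flow with $1<\gamma<3$ and large $M_\infty$. Their paper is the starting point of this one.

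Global piecewise smooth solutions are known for potential flow at high speed [5, 8, 14, 15]. For the full Euler equations, S. Chen [4] proved local existence, and Xu–Yin [19] obtained a nonexistence result for globally stable flows with a single shock. The latter does not conflict with our theorem, which allows further waves and does not assert uniform convergence of the entropy. For Lipschitz wedges, where the background is piecewise constant, see Chen–Zhang–Zhu [3]. To our knowledge, all earlier global stability theorems for supersonic conical shocks require a fast incoming flow.

In [1, 2, 18], a large Mach number makes the shock layer thin, so that stability reduces to an inequality between reflection coefficients. Without that assumption, three difficulties arise.

First, the background has large variation, and sound and entropy waves interact throughout the layer. Low frequencies then lead to a non-selfadjoint eigenvalue problem. We exclude unstable eigenvalues by two multiplier identities. The second uses the oscillation of the entropy wave and covers strong shocks with nearly sonic downstream flow.

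Second, the usual Glimm functional does not detect cancellation among the waves scattered by the background. We remove this scattering to leading order by a Volterra transformation built into the scheme.

Third, the cone is characteristic for the entropy waves, whose total variation need not decay. We weight these waves by their distance to the cone.

Several ideas come from earlier work. The scheme builds on Glimm [12] and Dafermos–Hsiao [10]. Nonlocal changes of unknowns were used by Dafermos to redistribute damping in BV theory; see [9]. Position-dependent weights appear in Coron et al. [6]. Equation (3.7), and the combination of high-frequency damping with linear decay, are familiar from the Sobolev theory of waves; see Faye–Rodrigues [11] and the references there.

In §2, we analyze the linear modes. The scheme is defined in §3, and its interaction estimates are proved in §4. We bound the approximate solutions in §5 and pass to the limit on finite intervals in §6. The Main Theorem is proved in §7.

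## 2. Self-Similar Solutions and Their Linear Modes

In this section, all coefficients are evaluated on $\bar U_{\sigma_0}$. A prime denotes $d/d\theta$, and the subscript $s$ denotes a value just behind the shock. Set
$$
A=\cot\theta,\quad B=\frac\kappa n,\quad N=P-1,\quad E=M^{-2},\quad \tau=\frac nw=\frac1{A+B},\quad\varrho=\rho\sin\theta .
$$
By (1.2) and the Bernoulli law,
$$
\begin{aligned}
&K'=N(A+B),&&(\log\rho)'=-NB,&&(\log q)'=NEB,\\
&(\log\kappa)'=-(2+N)A,&&(\log n)'=A+(2+N)B,&&(\log w)'=-\tau .
\end{aligned}\tag{2.1}
$$
With $n_\infty=u_\infty\sin\sigma_0$, introduce the shock parameters
$$
m=\frac{n_s}{c_s}<1,\quad r=1-\frac{n_s}{n_\infty}=1-\frac{\rho_\infty}{\rho_s},\quad \lambda=\frac{n_s(n_\infty-n_s)}{c_s^2}=\frac{p_s-p_\infty}{\gamma p_s},\quad d=\frac1\lambda-\gamma>0.
$$
The Rankine–Hugoniot relations give $(\gamma+1)\lambda=2(1-m^2)$. Since $r=\lambda/(m^2+\lambda)$ and $w_s\tan\sigma_0=n_\infty$, we have
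$$
\kappa_s=rw_s,\qquad(\gamma+1)r=2(1-dr),\qquad N_s=\frac{1-r}{1-dr},\qquad m^2=\frac{1-r}{2-r-dr}. \tag{2.2}
$$

As $\theta$ decreases from $\sigma_0$, $\kappa$ stays positive, $n$ decreases, and $c$ increases, so $n<c$ persists. Moreover, $\kappa\sin^2\theta$ increases while $\kappa\le q$ is bounded. Hence $n$ does vanish at a positive angle $\theta_c$.

On $[\theta_c,\sigma_0]$, the functions $n,q,M,N,\tau$ are increasing, and $w,c$ are decreasing. System (1.2) is regular at both endpoints, and $n'(\theta_c)=2w>0$. Thus $\theta_c(\sigma)$ is smooth, and $\bar U_\sigma(\theta)$ extends smoothly to a neighborhood of $\{\sigma_0\}\times[\theta_c,\sigma_0]$. We always use this extension, also in (1.4).

**Lemma 2.1.** *On $(\theta_c,\sigma_0]$,*
$$
A\ge NB,\qquad\frac\kappa w\ge r,\qquad\frac{n^2}{q^2-c^2}\le\frac{2(1+r)}{(\gamma+1)r}. \tag{2.3}
$$

**Proof.** The first inequality is equivalent to $nw\tan\theta\le c^2$. The left side is increasing, since $(w\tan\theta)'=w+\kappa\tan^2\theta$, and the right side is decreasing. At the shock, $n_sn_\infty=(m^2+\lambda)c_s^2<c_s^2$.

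It follows that $PA\ge\tau w^2/(c^2-n^2)\ge\tau$. By (2.1), $\kappa/w$ is decreasing, which proves the second inequality. Finally,
$$(q^2-c^2)'=(\gamma+1)Pn\kappa=(\gamma+1)nn'\frac{P\kappa}{w+P\kappa}\ge\frac{(\gamma+1)r}{1+r}\,nn'.$$
Integration from $\theta_c$ and (A1) give the third. $\square$

Let $(\tilde p,\tilde\vartheta,\tilde S)$ be an infinitesimal perturbation. Let $\eta_0(t)$ and $\eta_1(t)$ be the angular displacements of the cone and of the shock. With $\mathbf u^\perp=(-v,u)$, put
$$
\mathbf a=-\frac{\tilde p}{\rho q^2}\mathbf u+\tilde\vartheta\,\mathbf u^\perp,\qquad\mathbf j=\mathbf a-\frac{\mathbf u\cdot\mathbf a}{c^2}\mathbf u,\qquad a=\mathbf a\cdot\mathbf e_R,\qquad j=\mathbf j\cdot\mathbf e_\theta .
$$
Thus $\mathbf a$ and $\rho\mathbf j$ are the variations of $\mathbf u$ and $\rho\mathbf u$ at fixed entropy.

**Lemma 2.2.** *In the coordinates $(t,\theta)$, the linearized equations are*
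$$
\begin{aligned}
a_\theta+K'a&=P(\partial_t+1)j+\frac{wE'}{\gamma-1}\tilde S,\\
(\varrho j)_\theta+2K'\varrho j&=\varrho P(M^2-1)(\partial_t+2)a-\frac{\varrho nE'}{\gamma-1}\tilde S,\\
\tau\tilde S_\theta&=P\tilde S_t .
\end{aligned}\tag{2.4}
$$
*At the shock, with $\tilde\beta=\eta_1+\dot\eta_1$,*
$$
a=-a_1\tilde\beta,\qquad j=\kappa_s(J\tilde\beta+\eta_1),\qquad\tilde S=\frac{(\gamma-1)\lambda\kappa_s}{n_s}\tilde\beta, \tag{2.5}
$$
*where $a_1=rn_s(1+\lambda E_s)>0$ and $J=\lambda(d+1-E_s)>0$. At the cone,*
$$
\dot\eta_0=j/q-2\eta_0,\qquad\text{and}\qquad j=q\eta_0\ \text{ (direct)}\quad\text{or}\quad a=0\ \text{ (inverse)}. \tag{2.6}
$$

**Proof.** For smooth flows, (1.1) is equivalent to
$$
\mathbf u\cdot\nabla\vartheta+\frac E{\gamma p}\mathbf u^\perp\!\cdot\nabla p=0,\qquad \mathbf u^\perp\!\cdot\nabla\vartheta+\frac vy+\frac{1-E}{\gamma p}\mathbf u\cdot\nabla p=0,\qquad\mathbf u\cdot\nabla S=0. \tag{2.7}
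$$
For constant $S$, the first two left sides are $\operatorname{curl}\mathbf u$ and $(y\rho)^{-1}\operatorname{div}(y\rho\mathbf u)$. Apart from the common factor $q$, they depend on $S$ only through $E$, which is a function of $S+\frac{\gamma-1}\gamma\log p$. On the background, therefore, $\partial_SE\,\nabla p/(\gamma p)=\nabla E/(\gamma-1)$. This gives
$$
\operatorname{curl}\mathbf a=-\frac{\tilde S}{\gamma-1}\mathbf u^\perp\!\cdot\nabla E,\qquad\operatorname{div}(y\rho\mathbf j)=\frac{y\rho\tilde S}{\gamma-1}\mathbf u\cdot\nabla E,\qquad \mathbf u\cdot\nabla\tilde S=0.
$$
We obtain (2.4) by substituting
$$\mathbf a\cdot\mathbf e_\theta=Pj-K'a,\qquad \mathbf j\cdot\mathbf e_R=K'j-P(M^2-1)a,\qquad\partial_\theta|_R=\partial_\theta|_t-K'\partial_t.$$

Along the shock polar $G(\sigma)$, with the polar frame taken at the angle $\sigma$,
$$\mathbf u=\mathbf u_\infty+(n_\infty-n_s)\mathbf e_\theta,\qquad\rho\mathbf u=\rho_\infty\mathbf u_\infty+(\rho_s-\rho_\infty)w_s\mathbf e_R.$$
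Hence $\mathbf e_R\cdot d\mathbf u=-rn_\infty\,d\sigma$ and $\mathbf e_\theta\cdot d(\rho\mathbf u)=\rho_s\kappa_s\,d\sigma$. Differentiating the Bernoulli law and $p_s=p_\infty+\rho_\infty n_\infty(n_\infty-n_s)$ gives
$$\frac{c_s^2}{\gamma-1}\,dS=\frac{dc_s^2}{\gamma-1}-\frac{dp_s}{\rho_s}=r^2n_\infty w_s\,d\sigma .$$
Insert these expressions into
$$\mathbf a=d\mathbf u+\frac{E}{\gamma-1}\mathbf u\,dS,\qquad\rho\mathbf j=d(\rho\mathbf u)+\Big(1+\frac E{\gamma-1}\Big)\rho\mathbf u\,dS.$$
This yields the terms of (2.5) containing $\tilde\beta$, which is the variation of the shock inclination. The term $\kappa_s\eta_1$ comes from the displacement of the shock, since $\bar{\mathbf u}'=-P\kappa\mathbf e_\theta$.

Finally, (2.6) follows from $\bar\vartheta'=-1$, $\bar p'=0$, $j=q\tilde\vartheta$, and $a=-\tilde p/(\rho q)$ at $\theta_c$. $\square$

**Proposition 2.3.** *Problem (2.4)–(2.6) has no nonzero solution proportional to $e^{\mu t}$ with $\operatorname{Re}\mu\ge0$ and with $a,j$ continuous on $[\theta_c,\sigma_0]$.*

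**Proof.** Suppose that such a solution exists. If $\tilde\beta=0$, then $\eta_1=0$, and (2.4)–(2.6) force the solution to vanish. We may therefore take $\tilde\beta=e^{\mu t}$ and omit the factor $e^{\mu t}$.

1\. *Normalization.* Define $\zeta\in(-\infty,0]$ by $d\zeta=P\tau^{-1}d\theta$ and $\zeta(\sigma_0)=0$. By (2.1),
$$\xi:=e^{2\zeta}=\frac{e^{2K}\varrho n}{\varrho_sn_s}.$$
Put
$$
\mathsf a=\frac{e^Ka}{a_1},\qquad\mathsf j=\frac{e^{2K}\varrho j}{\varrho_s\kappa_s},\qquad H=\frac{a_1\tau e^K\varrho}{\varrho_s\kappa_s},\qquad f_2=\lambda\xi|E_\zeta|,\qquad f_1=\frac{f_2}H .
$$
Since $\tilde S=\tilde S_se^{\mu\zeta}$, the problem becomes
$$
\mathsf a_\zeta=(\mu+1)\frac{\tau^2}H\mathsf j-f_1e^{\mu\zeta},\qquad\mathsf j_\zeta=(\mu+2)(M^2-1)H\mathsf a+f_2e^{\mu\zeta}, \tag{2.8}
$$
with $\mathsf a(0)=-1$ and $\mathsf j(0)=J+(\mu+1)^{-1}$. In the direct problem, (2.6) gives $(\mu+1)\eta_0=0$. Hence, in either problem, one of $\mathsf a,\mathsf j$ vanishes at $\zeta=-\infty$.

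We have $E_\zeta=-(\gamma-1+2E)n^2\kappa/(q^2w)$, and $q^2(\gamma-1+2E)$ is constant. Thus $f_1$ is a constant multiple of $e^Kn^2\kappa q^{-4}$, and
$$
(\log f_1)'=(4+3N-4NE)B,\qquad(\log H)'=(2+N)(A+B)+\tau. \tag{2.9}
$$
Let $\lambda_1=\lambda(\gamma-1+2E_s)=1+\lambda E_s-J$. Then $\lambda_1\le\min\{(\gamma+1)\lambda,\,1+\lambda E_s\}$, and
$$
f_{1,s}=\frac{\lambda_1r}{1+\lambda E_s}\frac{w_s^2}{q_s^2}\le r\frac{w_s^2}{q_s^2},\qquad f_{2,s}=\lambda_1r\frac{n_s^2}{q_s^2}. \tag{2.10}
$$

2\. *The first multiplier.* By (2.8),
$$\operatorname{Re}(\bar{\mathsf a}\mathsf j)_\zeta\ge\frac{\tau^2}H|\mathsf j|^2-f_1|\mathsf j|+2(M^2-1)H|\mathsf a|^2-f_2|\mathsf a|.$$
Completing the squares and integrating, we find
$$
J<\int_{-\infty}^0f_1f_2\Big(\frac1{4\tau^2}+\frac1{8(M^2-1)}\Big)d\zeta. \tag{2.11}
$$
Let $\Theta=f_1f_2\,wq^4/(n^2\kappa w_s^2)$, so that $f_1f_2\,d\zeta=n^2w_s^2q^{-4}\,\Theta PB\,d\theta$. By (2.1), (2.3), and (2.9),
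$$(\log\Theta)'=2PA+(6+5N-4NE)B\ge(6+3N+2N^2)B\ge5PB.$$
Therefore $\int\Theta PB\,d\theta\le\Theta_s/5$. By (2.10), $\Theta_s=\lambda_1^2r/(1+\lambda E_s)\le(\gamma+1)\lambda r$. Using $w_s\le w\le q$, $c\le q$, and (2.3) in (2.11), we obtain
$$J<\frac{(\gamma+1)\lambda r}{20}\Big(1+\frac{1+r}{(\gamma+1)r}\Big).$$
Since $(\gamma+1)r<2$, this implies
$$
d+1-E_s<\frac{3+r}{20}. \tag{2.12}
$$
In particular, $d<\frac15$.

If $r\le\frac12$, then (2.2)–(2.3) give
$$M_s^2-1\ge\frac{(1-dr)(1-r)}{(1+r)(2-r-dr)}\ge\frac29(1-d).$$
Then $1-E_s\ge\frac2{11}(1-d)$, so $d+1-E_s\ge\frac2{11}>\frac7{40}$. This contradicts (2.12). We are left with the case
$$
r>\tfrac12,\qquad d<\tfrac15,\qquad N\le N_s\le\tfrac59 .
$$

3\. *The second multiplier.* In this case, (2.3) and (2.9) give
$$
(\log f_1)_\zeta\ge\frac{4-N}{1+N}\,\frac\kappa w\ge\frac{31}{14}r>1,\qquad(\log f_2)_\zeta>2. \tag{2.13}
$$
Define $F_i(\zeta)=\int_{-\infty}^\zeta f_ie^{\mu\zeta'}d\zeta'$. For $l=0,1,2$,
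$$(\mu+l)F_i=f_ie^{\mu\zeta}-\int_{-\infty}^\zeta(\partial_\zeta f_i-lf_i)e^{\mu\zeta'}d\zeta',\qquad|\partial_\zeta f_i-lf_i|\le\partial_\zeta f_i .$$
Consequently,
$$|(\mu+l)F_i|\le2f_i,\qquad\operatorname{Re}\big(\mu F_1(0)\big)\ge0.$$
Also, $|F_1(0)|\le\int f_1\,d\zeta\le\frac{14}{31}<\frac12$ by (2.10) and (2.13).

Set $\varsigma=1-F_1(0)\neq0$. Writing $\bar\mu=2\operatorname{Re}\mu-\mu$, we get
$$
\begin{aligned}
\operatorname{Re}\big(\varsigma(\bar\mu+1)\big)&=1+\operatorname{Re}\mu-(1+2\operatorname{Re}\mu)\operatorname{Re}F_1(0)+\operatorname{Re}(\mu F_1(0))\ge\tfrac12,\\
\operatorname{Re}\big(\varsigma(\mu+2)\big)&\ge2-2f_{1,s}\ge2(1-r).
\end{aligned}
$$
The functions $\mathsf a_*=\mathsf a+F_1$ and $\mathsf j_*=\mathsf j-F_2$ solve
$$\partial_\zeta\mathsf a_*=(\mu+1)\frac{\tau^2}H(\mathsf j_*+F_2),\qquad\partial_\zeta\mathsf j_*=(\mu+2)(M^2-1)H(\mathsf a_*-F_1).$$
Hence
$$
\operatorname{Re}(\varsigma\bar{\mathsf a}_*\mathsf j_*)_\zeta\ge\frac{\tau^2}H\Big(\frac12|\mathsf j_*|^2-2|\varsigma|f_2|\mathsf j_*|\Big)+2(M^2-1)H\Big((1-r)|\mathsf a_*|^2-|\varsigma|f_1|\mathsf a_*|\Big).
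$$
The product $\bar{\mathsf a}_*\mathsf j_*$ vanishes at $-\infty$, and $\mathsf a_*(0)=-\varsigma$. We complete the squares, integrate, and divide by $|\varsigma|^2$ to obtain
$$
J-\int_{-\infty}^0f_2\,d\zeta<\int_{-\infty}^0f_1f_2\Big(2\tau^2+\frac{M^2-1}{2(1-r)}\Big)d\zeta. \tag{2.14}
$$

Integration by parts shows that the left side equals $\lambda\big(d+\int_0^1(1-E)\,d\xi\big)$. The right side equals $\lambda\int_0^1\Xi\,(1-E)\,d\xi$, where
$$\Xi=\frac12f_1|E_\zeta|\Big(\frac{2n^2}{q^2-c^2}\frac{q^2}{w^2}+\frac{M^2}{2(1-r)}\Big).$$
By (2.13), $f_1|E_\zeta|=f_1f_2/(\lambda\xi)$ is increasing. By (2.10), it is therefore at most $(\gamma+1)r^2w_s^2n_s^2/q_s^4$. Since $q/w$ and $M$ are increasing, (2.2)–(2.3) yield
$$\Xi\le rm^2\Big(2(1+r)+\frac1{2(1-r)}\Big)=\frac{\frac52r-2r^3}{2-r-dr}<1.$$
The last inequality holds because $d<\frac15$ and $1+1+2r^3\ge3\sqrt[3]2\,r>\frac{37}{10}r$. This contradicts (2.14). $\square$

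**Corollary 2.4.** $dg_\sigma/d\sigma\ne0$ *at* $\sigma_0$.

**Proof.** Otherwise $\partial_\sigma\bar U_\sigma$, with $\eta_0=d\theta_c/d\sigma$ and $\eta_1=1$, would solve (2.4)–(2.6) with $\mu=0$. $\square$

## 3. Riemann Problems and Approximate Solutions

The velocity component normal to a level curve of $t$ is $Pw/\sqrt{1+K'^2}$. It exceeds $c$ because $M>1$. If $\theta$ is frozen in the coefficients and the source is dropped, (1.1) becomes the planar steady Euler system with a time-like direction.

We use the following standard facts about that system [3, 9]. It is strictly hyperbolic, with families ordered as $-,0,+$. The acoustic families $\pm$ are genuinely nonlinear, and $S$ increases in the flow direction across their admissible shocks. The family $0$ consists of contact discontinuities, across which $p$ and $\vartheta$ are continuous. The wave curves are of class $C^{2,1}$.

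### 3.1. The problem on a strip

Fix $\sigma$ near $\sigma_0$. Write the cone and the shock as $\theta_b=\theta_c(\sigma)+\eta_0(t)$ and $\theta_\chi=\sigma+\eta_1(t)$. Put $Y=(\eta_0,\eta_1)$, and define $z\in[0,1]$ by $\theta=(1-z)\theta_b+z\theta_\chi$. A curve of inclination $\beta$ satisfies
$$\frac{d\theta}{dt}=\mathsf v(\beta,\theta):=\frac{\tan(\beta-\theta)}{1-K'(\theta)\tan(\beta-\theta)}.$$
If $\beta(t)$ is the inclination of the shock, the boundary conditions are
$$
\Pi U=g,\quad\dot\eta_0=\mathsf v(\vartheta,\theta_b)\quad\text{at }z=0;\qquad U=G(\beta),\quad\dot\eta_1=\mathsf v(\beta,\theta_\chi)\quad\text{at }z=1. \tag{3.1}
$$

On the reference flow, set $\hat M=\sqrt{M^2-1}$ and
$$W_0=\tilde S,\qquad W_\pm=\Big(\frac{e^{3K}\varrho}{\hat M}\Big)^{1/2}\exp\Big(\pm\frac32\int_{\theta_c}^\theta P\hat M\Big)\,(j\mp\hat Ma).$$
These formulas define a smooth invertible matrix $\mathcal R(z)$ with $(\tilde p,\tilde\vartheta,\tilde S)=\mathcal R(z)W$. By (2.4), the coefficient of $j\mp\hat Ma$ in $(\partial_\theta\pm P\hat M\partial_t)(j\mp\hat Ma)$ is
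$$-\tfrac12\big(\log(e^{3K}\varrho/\hat M)\big)'\mp\tfrac32P\hat M.$$
Thus (2.4)–(2.6) take the form
$$
\begin{cases}
W_t+\Lambda(z)W_z=\mathcal C(z)W,\\
W_+=\pm W_-+O(\eta_0)\quad\text{at }z=0,\\
W_-=\mathsf r_sW_++O(\eta_1),\quad W_0=\mathsf r_0W_++O(\eta_1)\quad\text{at }z=1,\\
\dot Y=O\big(Y,\,W_-|_{z=0},\,W_+|_{z=1}\big),
\end{cases}\tag{3.2}
$$
where each $O(\cdot)$ stands for a fixed linear function.

The matrix $\Lambda$ is diagonal, with $\Lambda_-<\Lambda_0\le0<\Lambda_+$, and $\Lambda_0$ is a positive multiple of $-\tau/P$. The matrix $\mathcal C$ has zero diagonal and zero entropy row, and its entropy column vanishes at $z=0$. Moreover,
$$
|\mathsf r_s|=\exp\Big(-3\int_{\theta_c}^{\sigma_0}P\hat M\Big)\,\frac{|\kappa_sJ-\hat M_sa_1|}{\kappa_sJ+\hat M_sa_1}<1.
$$
Fix $k_*>1$ with $k_*|\mathsf r_s|<1$.

For the nonlinear problem, define $W$ by $U=\bar U_\sigma(\theta)+\mathcal R(z)W$. Smooth solutions satisfy
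$$
W_t+\mathcal AW_z=\mathcal S, \tag{3.3}
$$
where $\mathcal A$ and $\mathcal S$ are smooth in $(W,z,Y,\dot Y,\sigma)$. The *reference values* are $W=0$, $Y=\dot Y=0$, $\sigma=\sigma_0$. At these values, $\mathcal A=\Lambda$ and $\mathcal S_W=\mathcal C$. By (2.7), $\mathcal A$ is block diagonal with respect to $W_{\rm ac}=(W_-,W_+)$ and $W_0$.

The source $\mathcal S$ vanishes for $W=0$. It also vanishes for arbitrary $W_0$ when $W_{\rm ac}=0$ and $z=\eta_0=0$. Indeed, $\nabla\bar p_\sigma=0$ on the cone, so changing $E$ does not affect (2.7) there. Hence
$$
\mathcal S=\mathcal S_1W_{\rm ac}+(z\mathcal S_2+\eta_0\mathcal S_3)W_0 \tag{3.4}
$$
with smooth coefficients $\mathcal S_i$.

For $X=(W,Y)$, define
$$
\|X\|_0=|Y|+\int_0^1(|W_{\rm ac}|+z|W_0|)\,dz,\qquad\|X\|_1=\|X\|_0+\int_{(0,1)}(|dW_{\rm ac}|+z|dW_0|).
$$
Note that $\|W_0\|_{L^1}+\|zW_0\|_{BV}\le C\|X\|_1$.

### 3.2. Riemann problems

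Freeze $(z,Y)$, and measure the strength $\alpha_i$ of an $i$-wave by the increment of $W_i$. The jump of $W$ across a wave is then
$$
\alpha_0e_0\qquad\text{or}\qquad\alpha_\pm\big(e_\pm+\mathsf d_\pm(\alpha_\pm,W,z,Y,\sigma)\big), \tag{3.5}
$$
where $W$ is the left state. The functions $\mathsf d_\pm$ are $C^{1,1}$, and they vanish for every $z$ at $\alpha_\pm=0$ and the reference values. Within distance $C\varepsilon$ of these values, we therefore have
$$
|\mathsf d_\pm|+|\partial_z\mathsf d_\pm|\le C\varepsilon. \tag{3.6}
$$

Besides the usual Riemann problem, we need two boundary problems.

* *At the cone*, we find a state $W^b$ with $\Pi U^b=g$ that is joined to $W(0+)$ by a $+$-wave.
* *At the shock*, we find $\beta$ such that $W(1-)$ is joined to $G(\beta)$ by a $-$-wave and a contact.

Both have locally unique $C^2$ solutions by the implicit function theorem. For the first, we use $|\Pi\mathcal R(0)e_+|=|\Pi\mathcal R(0)e_-|\ne0$. For the second, we use $\kappa_sJ+\hat M_sa_1\neq0$.

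### 3.3. The scheme

Since the $\Lambda_i$ are distinct and $\mathcal C$ has zero diagonal, there is a smooth matrix $\mathcal J(z)$, with zero diagonal and zero entropy row, such that
$$
\Lambda\mathcal J-\mathcal J\Lambda=\mathcal C. \tag{3.7}
$$
Let $\delta>0$ be small. Let $\psi$ be smooth, equal to $1$ on $[\delta,1-\delta]$, zero outside $[\frac\delta2,1-\frac\delta2]$, and monotone in between. Define
$$(\mathcal KV)(z)=\psi(z)\int_0^z\psi\mathcal JV\,dz'.$$
We use the same formula when $V$ is a measure.

In §§3–4, constants $C$ and $c_0>0$ are independent of $\delta$, while $C_\delta$ may depend on it. The operator $\mathcal K$ is of Volterra type, and $\|\mathcal KV\|_{BV}\le C\|V\|_{L^1(\delta/2,1)}$. Hence $I+\mathcal K$ is invertible on $L^1$ and on $BV$, uniformly in $\delta$. It is also invertible for the norms $\|\cdot\|_0$ and $\|\cdot\|_1$. We write
$$W=V+Z,\qquad Z=\mathcal KV.$$
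The function $Z$ vanishes near both boundaries, and its entropy component is zero.

We first work on $0\le t\le T$, with initial data $X^{\rm in}$ of bounded variation. Let $x_0$ be the initial abscissa of the cone. Assume that $g(x_0)=g_\sigma$, and put
$$\omega=\mathrm{T.V.}\{g:[x_0,2e^Tx_0]\}.$$
Take nodes $z_l=l\Delta z$ in $[0,1]$, with $1/\Delta z\in\mathbb N$ and $\Delta z<\delta$. The time step $h$ is a fixed multiple of $\Delta z$, so small that all wave speeds have modulus less than $\Delta z/(2h)$.

At time $kh$, the unknowns are $Y^k$ and a function $V^k$ that is constant on each cell. Put $X^k=((I+\mathcal K)V^k,Y^k)$. Initially, $Y^0=Y^{\rm in}$, and $V^0$ equals on each cell the left limit of $(I+\mathcal K)^{-1}W^{\rm in}$ at the right endpoint of that cell. The scheme is continued as long as
$$
\|V^k\|_{BV}+|Y^k|+|\sigma-\sigma_0|+\omega\le\varepsilon, \tag{3.8}
$$
where $\varepsilon$ will be chosen after $\delta$. Omitting the index $k$, one step consists of three operations.

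1\. *Riemann problems.* Solve the Riemann problem for $W$ at each node, including the two boundary nodes. At the cone, use the value $g^k$ of $g$ at the current abscissa. Define $\dot Y$ by (3.1). Write the fan at $z_l$ as $V_l(\xi)+Z(z_l)$, where $\xi$ now denotes the speed in the variable $z$.

2\. *Sampling.* Let $\varpi_k$ be independent and uniformly distributed in $(0,1)$. The functions $V_l((z-z_l)/h)$, for $|z-z_l|<\Delta z/2$, fit together into one function on $(0,1)$. On $(z_l,z_{l+1})$, let $\hat V$ be its value at $z_l+\varpi_k\Delta z$.

3\. *Source.* Let $\mathcal N$ be the atomic measure with mass $\int\xi\,dV_l(\xi)$ at $z_l$, and let $\mathrm{Av}$ denote averaging over cells. Set
$$
\mathcal G=\mathrm{Av}\,(I+\mathcal K)^{-1}(\mathcal S-\mathcal AZ_z+\mathcal K\mathcal N),\qquad V^{k+1}=\hat V+h\mathcal G,\qquad Y^{k+1}=Y+h\dot Y. \tag{3.9}
$$

Under (3.8), we have $|\dot Y|\le C\varepsilon$. The abscissas of the cone therefore increase and remain in $[x_0,2e^Tx_0]$. Thus $|g^k-g_\sigma|\le\omega$ and $\sum_k|g^{k+1}-g^k|\le\omega$.

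## 4. Interaction Estimates

Assume (3.8) at step $k$, and let $\alpha_{l,i}$ be the wave strengths at $z_l$. Their absolute values sum to at most $C\varepsilon$. Define
$$\mathcal L=\sum_l\big(|\alpha_{l,-}|+|\alpha_{l,+}|+z_l|\alpha_{l,0}|\big),\qquad\mathcal Z=\|X\|_0+\omega+\varepsilon\mathcal L.$$
Let $D$ be the part of $\mathcal L$ that comes from the nodes in $[0,\delta]\cup[1-\delta,1]$.

Contacts do not change $W_{\rm ac}$. By (3.5), the acoustic strengths at an interior node are thus comparable to the jump of $V_{\rm ac}$. The wave at the cone has strength $O(|V_{\rm ac}(0+)|+|Y|+\omega)$. Consequently,
$$
\|X\|_1\le C_\delta(\mathcal L+\|X\|_0),\qquad\mathcal L\le C_\delta(\|X\|_1+\omega). \tag{4.1}
$$

The purpose of $\mathcal K$ is the following estimate, in which $\mathcal L$ appears only through $D$ and $\varepsilon\mathcal L$.

**Lemma 4.1.** $\ \|\mathcal G\|_{BV}+|\dot Y|\le CD+C_\delta\mathcal Z$.

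**Proof.** Write $f\simeq\tilde f$ if $\|f-\tilde f\|_{BV}\le C_\delta\mathcal Z$. The coefficients $\mathcal A$ and $\mathcal S_i$ differ from their reference values by at most $C\varepsilon$ in $BV$. By (3.4) and (4.1),
$$\mathcal S\simeq\mathcal CW\simeq\mathcal CV,\qquad\mathcal AZ_z\simeq\Lambda Z_z\simeq\psi^2\Lambda\mathcal JV.$$
The mass of $\mathcal N$ at $z_l$ equals $\Lambda(z_l)$ times the jump of $V$, up to $O(\varepsilon)\sum_i|\alpha_{l,i}|$. Since $z\ge\delta/2$ on the support of $\psi$, integration by parts gives
$$\mathcal K\mathcal N\simeq\psi\int_0^z\psi\mathcal J\Lambda\,dV\simeq\psi^2\mathcal J\Lambda V.$$
By (3.7), therefore,
$$\mathcal S-\mathcal AZ_z+\mathcal K\mathcal N\simeq(1-\psi^2)\mathcal CV.$$

The right side is supported in the two layers of width $\delta$. We bound a value of $V$ in a layer by an average plus a variation. This gives
$$\|V_{\rm ac}\|_{BV(0,\delta)}+\|V\|_{BV(1-\delta,1)}+\delta|V_0(\delta-)|\le CD+C_\delta\|X\|_0.$$
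Since $|V_0(z)|\le|V_0(\delta-)|+\int_{(z,\delta)}|dV_0|$, the same bound holds for $\|zV_0\|_{BV(0,\delta)}$. The entropy column of $\mathcal C$ has a factor $z$, and $\psi^2$ has total variation $2$. This proves the estimate for $\mathcal G$.

Finally, $|\dot Y|\le C(|V_{\rm ac}(0+)|+|V(1-)|+|Y|+\omega)$. $\square$

Sampling relocates the waves without changing their order or their total strength. A wave, or a piece of a rarefaction, of speed $\xi$ moves to the next node in its direction of travel with probability $h|\xi|/\Delta z$. Otherwise it stays in place.

Each node thus receives at most two consecutive partial fans, $\alpha$ on the left and $\alpha'$ on the right. The jump of $\hat V$ at an interior node is the sum of their jumps. Let $\alpha^*$ be the fan issuing from the node at step $k+1$.

As usual, two waves *approach* if the left one belongs to a faster family, or if they belong to the same acoustic family and one of them is a shock. We use the following notation.

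* $I_k$ is the sum, over all nodes, of $|\alpha_i||\alpha'_{i'}|$ for approaching pairs.
* $I_k^b$ is the total strength of the acoustic waves arriving at the two boundary nodes.
* $\mathbf b^k$ consists of the pressure and flow angle of the cone state $W^b$, together with the shock inclination $\beta$.
* $\mathcal E_k=|g^{k+1}-g^k|+hD+C_\delta h\mathcal Z$, with $C_\delta$ sufficiently large.

**Lemma 4.2.** *The interior nodes satisfy*
$$
\sum|\alpha^*-\alpha-\alpha'|\le C(I_k+\mathcal E_k). \tag{4.2}
$$
*At the cone,*
$$
|\alpha_+^*-\alpha_+|\le(1+C\varepsilon)|\alpha'_-|+C(I_k+\mathcal E_k). \tag{4.3}
$$
*At the shock,*
$$
|\alpha_-^*-\alpha'_-|\le(|\mathsf r_s|+C\varepsilon)|\alpha_+|+C\mathcal E_k,\qquad|\alpha_0^*-\alpha'_0|\le C(|\alpha_+|+\mathcal E_k). \tag{4.4}
$$
*Moreover, $|\mathbf b^{k+1}-\mathbf b^k|\le C(I_k+I_k^b+\mathcal E_k)$.*

**Proof.** We consider the three positions of the node.

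**Case 1.** *An interior node.* Starting from $W^{k+1}(z_l-)$, build a chain of waves of strengths $\alpha,\alpha'$, using the new parameters $(z_l,Y^{k+1})$.

Both $\|V^{k+1}-V^k\|_{L^1}$ and $h\|Z_z\|_\infty$ are at most $C_\delta\varepsilon h$. Hence the states of the new chain differ from the corresponding old states by at most $C_\delta\varepsilon h$. The same holds for $Y$, while $z$ changes by at most $\Delta z$. By (3.5)–(3.6), the contact jumps are unchanged, and each acoustic jump changes by at most $C_\delta\varepsilon h$ times its strength.

The end of the chain therefore differs from $W^{k+1}(z_l+)$ only by these errors and by $h$ times the jump of $\mathcal G$. Glimm's interaction estimate [12] states that the chain resolves into waves of strengths $\alpha+\alpha'$, up to a constant times the sum of its approaching products. Summing over the nodes, and using Lemma 4.1 and the Lipschitz continuity of the Riemann solver, we obtain (4.2).

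**Case 2.** *The cone.* Here $Z=0$. Let $\Delta W^b$ be the change of the cone state. Computing $W^{k+1}(0+)$ in two ways gives
$$
\Delta W^b+\alpha_+^*(e_++\mathsf d_+^*)=\alpha_+(e_++\mathsf d_+)+\alpha'_-(e_-+\mathsf d_-')+\alpha'_0e_0+h\mathcal G(0+). \tag{4.5}
$$
Since $|\mathsf d_+^*-\mathsf d_+|\le C(|\alpha_+^*-\alpha_+|+|\Delta W^b|+h|\dot Y|)$, it follows that
$$|\Delta W^b|+|\mathsf d_+^*-\mathsf d_+|\le C\big(|\alpha_+^*-\alpha_+|+|\alpha'_-|+|\alpha'_0|+\mathcal E_k\big).$$
Apply $\Pi\mathcal R(0)$ to (4.5). This functional annihilates $e_0$ and has the same modulus on $e_+$ and $e_-$. By the boundary condition, its value on $\Delta W^b$ is $O(\mathcal E_k)$. The contact thus contributes only $C|\alpha_+||\alpha'_0|\le CI_k$, and (4.3) follows. The acoustic components of (4.5) then bound the change of $(p,\vartheta)$ on the cone.

**Case 3.** *The shock.* Again $Z=0$, and only $+$-waves can arrive. Let $W^m$ be the left state of the retained fan $\alpha'$. Applied to $(W^m,Y^k)$, the shock solver returns $(\alpha',\beta^k)$. The new data are $Y^k+h\dot Y$ and
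$$W^m-\alpha_+(e_++O(\varepsilon))+h\mathcal G(1-).$$
The derivative of the solver at the reference values is given by (3.2). This proves (4.4) and the bound for $\beta^{k+1}-\beta^k$. $\square$

## 5. Glimm-Type Functional and Compactness of the Approximate Solutions

Let $\varphi_0(0)=0$, let $\varphi_0'=\delta^{-1/2}$ on $(0,2\delta)\cup(1-2\delta,1)$, and let $\varphi_0'=\delta$ elsewhere. Then $\varphi_0(1)\le5\sqrt\delta$. Put $\varphi_+=1-\varphi_0$ and $\varphi_-=k_*+\varphi_0$.

**Definition 5.1** (Glimm-type functional). Let $Q$ be the sum of the products of the absolute strengths of all approaching waves. Define
$$L=\sum_{l,i}\varphi_i(z_l)|\alpha_{l,i}|,\qquad F=L+C_*Q.$$

Every approaching pair contains an acoustic wave, so $Q\le C\varepsilon\mathcal L$. Hence $F$ and $\mathcal L$ are comparable, with constants depending on $\delta$.

**Proposition 5.2.** *The constants $C_*,\delta,\varepsilon$, and $\nu_0>0$ can be chosen, independently of $T$ and $h$, so that (3.8) implies*
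$$
F^{k+1}+c_0(I_k+I_k^b)\le(1-\nu_0h)F^k+Ch(\|X^k\|_0+\omega)+C|g^{k+1}-g^k|+\mathsf m_k. \tag{5.1}
$$
*Here $|\mathsf m_k|\le Ch$ and $\mathbb E_k\mathsf m_k=0$, where $\mathbb E_k$ is the expectation in $\varpi_k$. The constant $C$ may now depend on the chosen $\delta$.*

**Proof.** Let $\hat L$ be the value of $L$ on the relocated waves. Relocation preserves $Q$ if approaching pairs that land at the same node are still counted. By Lemma 4.2,
$$Q^{k+1}\le Q^k-I_k+C\varepsilon(I_k+I_k^b+\mathcal E_k).$$
Per unit of incident strength, reflection at the cone changes $L$ by at most $1+C\varepsilon-k_*$. Reflection at the shock changes it by at most $k_*|\mathsf r_s|-1+C(\varepsilon+\sqrt\delta)$. Both numbers are negative for small $\delta$ and $\varepsilon$. Choosing $C_*$ large, independently of $\delta$, we get
$$
F^{k+1}+c_0(I_k+I_k^b)\le F^k+(\hat L-L)+C\mathcal E_k, \tag{5.2}
$$
with $C$ independent of $\delta$.

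Acoustic waves move in the direction in which their weights decrease, with speeds bounded away from zero. The speed of a contact does not depend on $S$. It is at most $-c_0z$ when $W_{\rm ac}=0$ and $Y=\dot Y=0$. In general, it is therefore at most $-c_0z+C(\|X\|_1+\omega)$. Since the contacts have total strength at most $C\varepsilon$, the relocation probabilities give
$$\mathbb E_k(\hat L-L)\le-c_0h\big(\delta^{-1/2}D+\delta\mathcal L\big)+C_\delta h\mathcal Z.$$

Choose $\delta$ so small that the first term absorbs the term $ChD$ in (5.2). Then choose $\varepsilon$ so small that half of the second term absorbs all terms $C_\delta h\varepsilon\mathcal L$. Now (5.1) holds with $\mathsf m_k=\hat L-\mathbb E_k\hat L$. $\square$

From now on, $\delta$ and $\varepsilon$ are fixed. Put
$$\varepsilon'=\|W^{\rm in}\|_{BV}+|Y^{\rm in}|+|\sigma-\sigma_0|+\omega,\qquad\mathsf s=\|X^{\rm in}\|_1+\omega.$$

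**Proposition 5.3.** *For each $T\geq1$, there are $\varepsilon_T,C_T>0$ with the following property. If $\varepsilon'\le\varepsilon_T$, then the scheme is defined up to time $T$ with probability tending to one as $h\to0$, and*
$$
\max_k(F^k+\|X^k\|_1)+\sum_k|\mathbf b^{k+1}-\mathbf b^k|\le C_T\mathsf s+o(1), \tag{5.3}
$$
$$
\mathrm{T.V.}\,W_0^k\le\mathrm{T.V.}\,W_0^{\rm in}+C_T\mathsf s+o(1), \tag{5.4}
$$
$$
F^k\le Ce^{-\nu_0kh}\|X^{\rm in}\|_1+Ch\sum_{k'<k}e^{-\nu_0(k-k')h}\|X^{k'}\|_0+C\omega+o(1). \tag{5.5}
$$
*Here $o(1)\to0$ in probability, uniformly in $k$, and $C$ does not depend on $T$.*

**Proof.** Stop the scheme at the first index at which (3.8) fails, and put $\mathsf m_k=0$ from then on. At that index, (3.8) still holds with $C\varepsilon$ in place of $\varepsilon$, so the Riemann problems remain solvable.

By Doob's inequality, $\max_k|\sum_{k'<k}\mathsf m_{k'}|$ has mean square $O(Th)$. Iterating (5.1), with summation by parts for the terms $\mathsf m_k$, proves (5.5).

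By (3.9) and Lemma 4.1,
$$
\|X^{k+1}-X^k\|_0\le Ch(F^k+\|X^k\|_0+\omega). \tag{5.6}
$$
Gronwall's inequality then bounds $F^k+\|X^k\|_0$ by $C_T\mathsf s+o(1)$. Summing (5.1) gives the same bound for $\sum_k(I_k+I_k^b+\mathcal E_k)$. Together with (4.1) and Lemma 4.2, this proves (5.3).

The unweighted sum $\sum_l|\alpha_{l,0}|$ increases by at most $C(I_k+I_k^b+\mathcal E_k)$ in one step. It differs from $\mathrm{T.V.}\,W_0^k$ by at most $C\mathcal L$. This proves (5.4).

These estimates hold up to and including the stopping index. They bound the left side of (3.8) by $C_T\varepsilon'+o(1)$. If $C_T\varepsilon_T<\varepsilon/2$, the probability of stopping tends to zero. $\square$

## 6. Convergence of the Approximate Solutions

Let $\mathbf b_\sigma$ be the value of $\mathbf b$ for the conical flow $\bar U_\sigma$.

**Theorem 6.1.** *If $\varepsilon'\le\varepsilon_T$, there is an entropy solution $X(t)$ of (1.1) and (3.1) on $[0,T]$ with data $X^{\rm in}$. It is Lipschitz in $\|\cdot\|_0$ with constant $C_T\mathsf s$, and*
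$$
\|X(t)\|_1+\|\mathbf b-\mathbf b_\sigma\|_{BV(0,T)}\le C_T\mathsf s,\qquad\mathrm{T.V.}\,W_0(t)\le\mathrm{T.V.}\,W_0^{\rm in}+C_T\mathsf s. \tag{6.1}
$$
*Moreover, with $C$ independent of $T$,*
$$
\|X(t)\|_1\le C\Big(e^{-\nu_0t}\|X^{\rm in}\|_1+\|X(t)\|_0+\int_0^te^{-\nu_0(t-t')}\|X(t')\|_0\,dt'+\omega\Big). \tag{6.2}
$$

**Proof.** 1\. *Consistency.* In the coordinates $(t,z)$, each conservation law has the form $\partial_t\mathsf F+\partial_z\mathsf H=\mathsf P$. The entropy inequality has the same form with $\le$. Here $\mathsf F$ depends smoothly on $(W,z,Y)$, and $\mathsf H,\mathsf P$ depend smoothly on $(W,z,Y,\dot Y)$. Since smooth solutions of (3.3) satisfy all these laws with equality,
$$
\mathsf H_W=\mathsf F_W\mathcal A,\qquad\mathsf F_W\mathcal S+\mathsf F_Y\dot Y+\mathsf H_z=\mathsf P, \tag{6.3}
$$
where the subscripts denote partial derivatives.

Write $W^{k+1}=\hat V+Z+\mathsf w$, with $\mathsf w=\mathcal K(\hat V-V)+h(I+\mathcal K)\mathcal G$. Both $\|\mathsf w\|_\infty$ and $\|\hat V-V\|_{L^1}$ are $O(h)$. Hence, up to $O(h^2)$ in $L^1$,
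$$\mathsf F^{k+1}=\mathsf F(\hat V+Z,z,Y)+\mathsf F_W\mathsf w+h\mathsf F_Y\dot Y,$$
with the derivatives evaluated at step $k$.

The contribution of the fan at $z_l$ to $\mathbb E_k\hat V-V$ is supported within $\Delta z$ of $z_l$, and its integral is $-h\int\xi\,dV_l$. Thus $\mathbb E_k\mathcal K(\hat V-V)=-h\mathcal K\mathcal N+O(h^2)$ in $L^1$. By (3.9),
$$\mathbb E_k\mathsf w=h(\mathcal S-\mathcal AZ_z)+O(h^2)\quad\text{in }L^1.$$
Inside each cell, $W_z=Z_z$. Therefore (6.3) gives
$$
\mathbb E_k(\mathsf F_W\mathsf w+h\mathsf F_Y\dot Y)=h\Big(\mathsf P-\frac{d\mathsf H}{dz}\Big)+O(h^2)\quad\text{in }L^1, \tag{6.4}
$$
where $d\mathsf H/dz$ is computed cell by cell.

Let $\phi(z)\ge0$ be smooth. In the integral of $\phi\,(\mathsf F(\hat V+Z,z,Y)-\mathsf F^k)$, we may freeze $\phi$, $z$, and $Z$ at the node whose fan is sampled. The error is $O(h)\|\hat V-V\|_{L^1}=O(h^2)$. Each fan is an entropy solution of the frozen system, so
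$$
\mathbb E_k\int_0^1\phi\,\big(\mathsf F(\hat V+Z,z,Y)-\mathsf F^k\big)dz\le-h\sum_l\phi(z_l)[\mathsf H]_l+O(h^2). \tag{6.5}
$$
Here $[\mathsf H]_l$ is the jump across the whole fan, and equality holds for the conservation laws. Combining (6.4)–(6.5) and integrating by parts, we obtain
$$
\mathbb E_k\int_0^1\phi(\mathsf F^{k+1}-\mathsf F^k)\,dz\le h\Big(\int_0^1(\phi_z\mathsf H+\phi\mathsf P)\,dz+\phi(0)\mathsf H^b-\phi(1)\mathsf H^s\Big)+O(h^2). \tag{6.6}
$$
The boundary fluxes $\mathsf H^b$ and $\mathsf H^s$ are those of $W^b$ and $G(\beta)$. They depend only on $(\mathbf b^k,Y^k)$, because the normal velocity vanishes on the cone.

2\. *Passage to the limit.* Apply (6.6) to $\phi(kh,\cdot)$ for a test function $\phi(t,z)$, and sum over $k$. Removing $\mathbb E_k$ introduces martingale differences of size $O(h)$, whose sum tends to zero in probability. We can therefore choose a sequence $h\to0$, and samples for each $h$, such that these errors vanish in the limit for a countable dense set of test functions. We can arrange at the same time that the terms $o(1)$ in Proposition 5.3 vanish.

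By Helly's theorem and the bound $\|W^{k+1}-W^k\|_{L^1}\le Ch$, a subsequence of $W$ converges in $L^1(0,1)$, uniformly in $t$. Along a further subsequence, $Y$ converges uniformly, and $\mathbf b$ and $\dot Y$ converge boundedly almost everywhere. The limit satisfies the conservation laws and the entropy inequality, with the limiting boundary fluxes.

The limit is a BV function, so it has traces, whose fluxes are those boundary fluxes. At the cone, the mass flux gives the slip condition, and the momentum flux then identifies the pressure. At the shock, which is noncharacteristic, the flux determines a nearby state uniquely, so the trace is $G(\beta)$. Hence (3.1) holds.

The estimates follow from (4.1), (5.3)–(5.6), and lower semicontinuity. $\square$

## 7. Global Existence and Asymptotic Behavior

Let $\mathcal B$ be the Banach space with norm $\|\cdot\|_1$. Its unit ball is compact for $\|\cdot\|_0$. Its elements with $W\in BV$ are dense, as one sees by making $W_0$ constant near $z=0$.

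**Lemma 7.1.** *Let $X(t)$ be bounded in $\mathcal B$ and Lipschitz in $\|\cdot\|_0$ on $[0,T]$. Suppose that it satisfies (3.2) with an additional measure $f$ in the differential equation for $W$, and with integrable errors in the remaining equations. Let $\mathsf e$ be the sum of $\iint(|f_{\rm ac}|+z|f_0|)$ and the $L^1$ norms of those errors. Then*
$$
\sup_t\|X(t)\|_0+\int_0^T\big(|W_{\rm ac}(t,0)|+|W(t,1)|\big)dt\le C_T(\|X(0)\|_0+\mathsf e). \tag{7.1}
$$
*The solutions of Theorem 6.1 satisfy these hypotheses with*
$$
\mathsf e\le C_T(\varepsilon'\|X^{\rm in}\|_1+\omega). \tag{7.2}
$$

**Proof.** The chain rule for BV functions [9] gives
$$\partial_t|W_i|+\Lambda_i\partial_z|W_i|\le|(\mathcal CW)_i|+|f_i|.$$
For $i=+,-,0$, integrate this against $1/\Lambda_+$, $k_*/|\Lambda_-|$, and $c_1z$, respectively, and add $c_1\frac d{dt}|Y|$. Recall that $k_*>1$ and $k_*|\mathsf r_s|<1$. If $c_1>0$ is small, the boundary terms are therefore at most
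$$-c_0\big(|W_-(t,0)|+|W_+(t,1)|\big)+C|Y|,$$
plus the errors. Since $\Lambda_0$ and the entropy column of $\mathcal C$ are $O(z)$, the interior terms are at most $C\|X\|_0$, plus the errors. Gronwall's inequality proves (7.1).

For a solution from Theorem 6.1, all arguments of $\mathcal A$ and $\mathcal S$ lie within $C_T\varepsilon'$ of the reference values. Off the jump set, (3.3) holds as an identity of measures, and $\mathcal A$ is block diagonal. Almost every jump is a single wave of the form (3.5), with speed $\Lambda_i+O(C_T\varepsilon')$. In particular, contacts make no contribution to $f_{\rm ac}$. Using (3.4), we conclude that
$$\iint(|f_{\rm ac}|+z|f_0|)\le C_T\varepsilon'\sup_t\|X(t)\|_1.$$
The conditions (3.1) at $z=0$ do not involve $W_0$. Taylor expansion thus bounds the remaining errors by $C_T(\varepsilon'\sup_t\|X\|_1+\omega)$. Now (6.1) gives (7.2). $\square$

**Proposition 7.2.** *Problem (3.2) defines a semigroup $\mathsf T(t)$ on $\mathcal B$, and $\|\mathsf T(t)X\|_1\le Ce^{-\nu_1t}\|X\|_1$ for some $\nu_1>0$.*

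**Proof.** Let $X$ have $W\in BV$. Let $X^\epsilon$ be a solution from Theorem 6.1 with data $\epsilon X$, with $\sigma=\sigma_0$ and $g\equiv g_{\sigma_0}$. Apply Lemma 7.1 to differences of the functions $X^\epsilon/\epsilon$. It shows that they converge, together with their traces, to a solution of (3.2) as $\epsilon\to0$. This solution is unique by (7.1).

By (6.1) and density, we obtain a linear semigroup on $\mathcal B$, bounded on bounded time intervals. From (6.2) and (7.1),
$$
\|\mathsf T(t)X\|_1\le Ce^{-\nu_0t}\|X\|_1+C_t\|X\|_0. \tag{7.3}
$$

We use the following theorem of Hennion [13]. Suppose that the unit ball of a Banach space $(\mathcal B,\|\cdot\|_1)$ is totally bounded for a second norm $\|\cdot\|_0$. If a bounded operator satisfies $\|\mathsf T^kX\|_1\le C\rho_0^k\|X\|_1+C_k\|X\|_0$ for all $k$, then its essential spectral radius is at most $\rho_0$.

By (7.3), the spectrum of the complexified operator $\mathsf T(1)$ outside the disk of radius $e^{-\nu_0}$ thus consists of isolated eigenvalues of finite multiplicity. Suppose that one of them has modulus at least one. Its eigenspace is finite-dimensional and invariant under $\mathsf T(t)$, which acts continuously on it. Hence (3.2) has a nonzero solution $e^{\mu t}X$ with $\operatorname{Re}\mu\ge0$. The functions $W_{\rm ac}$ and $zW_0$ are bounded, so the equations make $W_{\rm ac}$ Lipschitz. This contradicts Proposition 2.3.

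The spectral radius of $\mathsf T(1)$ is therefore less than one. $\square$

**Proposition 7.3.** *There are $T,\varepsilon_1,C>0$ such that, if $\varepsilon'\le\varepsilon_1$, the solution of Theorem 6.1 satisfies*
$$\|X(T)\|_1\le\tfrac12\|X^{\rm in}\|_1+C\omega.$$

**Proof.** Apply Lemma 7.1 to $X(t)-\mathsf T(t)X^{\rm in}$. By Proposition 7.2,
$$\|X(t)\|_0\le Ce^{-\nu_1t}\|X^{\rm in}\|_1+C_T(\varepsilon'\|X^{\rm in}\|_1+\omega).$$
We may assume that $\nu_1<\nu_0$. Substitution in (6.2) gives
$$\|X(T)\|_1\le(Ce^{-\nu_1T}+C_T\varepsilon')\|X^{\rm in}\|_1+C_T\omega,$$
with $C$ independent of $T$. Choose $T$ first, and then $\varepsilon_1$. $\square$

**Proof of the Main Theorem.** Fix $T$ as in Proposition 7.3. Since dilations act as translations in $t$, the preceding results apply on any interval of length $T$.

1\. *Data that are constant near the vertex.* For $t\le t_0$, with $t_0$ sufficiently negative, take the conical flow with $g_\sigma=g(0+)$. It exists by Corollary 2.4.

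Put $t_k=t_0+kT$, and suppose that the solution has been constructed up to $t_k$. Let $x_k$ be the abscissa of the cone at $t_k$. By Corollary 2.4, there is a unique $\sigma^k$ near $\sigma_0$ with $g_{\sigma^k}=g(x_k)$. Set
$$d_k=\|X(t_k)\|_1,\qquad\omega_k=\mathrm{T.V.}\{g:[x_k,2e^Tx_k]\},$$
where $X$ is taken relative to $\bar U_{\sigma^k}$. Thus $d_0=0$. Continue the solution to $t_{k+1}$ by Theorem 6.1.

Replacing $\sigma^k$ by $\sigma^{k+1}$ changes $X$ by at most $C\omega_k$ in $\mathcal B$, and does not change $\mathrm{T.V.}\,W_0$. Hence
$$
d_{k+1}\le\tfrac12d_k+C\omega_k,\qquad\mathrm{T.V.}\,W_0(t_{k+1})\le\mathrm{T.V.}\,W_0(t_k)+C(d_k+\omega_k). \tag{7.4}
$$
Since $|\log x_k-t_k|\le C$, the intervals defining $\omega_k$ have bounded overlap. Therefore
$$\sum_{l\le k+1}(d_l+\omega_l)+\mathrm{T.V.}\,W_0(t_{k+1})\le C\,\mathrm{T.V.}\,g,$$
with $C$ independent of $k$. Thus $\varepsilon'\le C\varepsilon_0$ at the next step, and the induction closes if $C\varepsilon_0\le\varepsilon_1$.

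Extend the solution by $U_\infty$ above the shock. Summing (6.1) over the intervals bounds the total variation of $\mathbf b$, including its jumps at the times $t_k$. This proves (1.5).

For $t\in[t_k,t_{k+1}]$, (6.1) and (7.4) give
$$\|X(t)\|_1\le C\sum_{l\le k}2^{l-k}\omega_l\le C\int_0^\infty e^{-\nu|t-\log x|}\,|dg(x)|,\qquad\nu=\frac{\log2}T.$$
The same integral bounds $|\sigma(t)-\sigma^k|\le C|g(e^t)-g(x_k)|$. This proves (1.6).

2\. *General data.* Apply the first step to $g(\max\{x,x_*\})$, and let $x_*\to0$. All estimates are uniform in $x_*$. On each bounded $t$-interval, Helly's theorem gives convergence of a subsequence of the solutions, the two boundaries, and $\mathbf b$. As in §6, the equations, the entropy inequality, the boundary conditions, and the estimates pass to a diagonal limit.

Both boundaries tend to the origin as $t\to-\infty$, and their inclinations stay near $\theta_c(\sigma_0)$ and $\sigma_0$. They are therefore Lipschitz graphs issuing from the vertex. In the direct problem, $b'=\tan g$, so the cone is the prescribed one.

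Finally, the right side of (1.6) tends to zero as $t\to\pm\infty$ by dominated convergence. If $g$ is eventually constant, it is $O(e^{-\nu t})$ as $t\to\infty$. $\square$
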